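\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VR}{{\rm V}_{\rm R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\vt}{v_{\rm tet}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{maintheorem}{Theorem}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title{Replica symmetry for hyperbolic fillings of least renormalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute renormalized volume from the volumes of right-angled polyhedra cut out by the geodesic planes over a fine circle packing, with an error that is uniform over all hyperbolic $3$-manifolds with a given conformal boundary. We use this and work of Agol, Storm and Thurston to study Riemann surfaces on which a finite Coxeter group acts by separating reflections. We show that the least renormalized volume of a filling can be computed on the fillings to which the action extends, and on such handlebodies if the chamber is planar. This proves the replica symmetry hypothesis of Lewkowycz and Maldacena for hyperbolic fillings in dimension three. We then determine a filling of least volume for the replica surface of any number of intervals, which confirms the gravitational prescription of Faulkner and Hartman for R\'enyi entropies and the phase transition predicted by Headrick.
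\end{abstract}

\maketitle

\section{Introduction}

A \emph{filling} of a closed Riemann surface $X$ of genus at least two is a convex cocompact hyperbolic $3$-manifold $M$ whose conformal boundary is identified with $X$. Epstein's construction \cite{Epstein} associates to the Poincar\'e metric $h$ of $X$ compact convex sets $N_r\subset M$, for $r$ large. Their boundaries are equidistant, and their induced metrics are asymptotic to $\frac14e^{2r}h$. The \emph{renormalized volume} of $M$ is the $W$-volume of $h$,
\begin{equation}\label{eq:VR}
\VR(M)=\vol(N_r)-\frac12\int_{\partial N_r}H\,da+r\pi\chi(X),
\end{equation}
where $H$ is the average of the principal curvatures. It does not depend on $r$ (see \cite{KS}). Up to normalization it is the action of three-dimensional gravity, so the dominant classical contribution to the partition function of $X$ is given by
\[
\cV(X)=\inf\{\VR(M): M\text{ is a filling of }X\}.
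\]
A surface has infinitely many fillings, and it is hard to compare any one of them with all the others.

Brock and Vargas Pallete \cite{BVP} showed that $W$-volume can be cut along the geodesic planes that rest on round circles of the conformal boundary. They then bounded it by passing to the group generated by the reflections in those planes, and to a polyhedron for that group. They used this to estimate the renormalized volume of classical Schottky groups, in connection with a question of Maldacena on the sign of $\cV$.

In this article we also consider reflection polyhedra, over very many small circles. Our comparison with renormalized volume is asymptotically exact, and we use it for a different problem: to decide which filling is the least.

Call $X$ \emph{equilateral} if it is glued from Euclidean equilateral triangles, with at least three at each vertex. Let $\tau_k$ be the triangulation obtained by dividing each triangle into $k^2$ equal ones. We will see that, for $k$ large, any filling $M$ can be slightly deformed so that its boundary carries a circle packing with nerve $\tau_k$. Removing the half-spaces over the circles and the dual circles leaves a right-angled polyhedral manifold of finite volume $v_k(M)$. Let $w_k$ be the corresponding volume for one half of a Fuchsian manifold.

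\begin{maintheorem}\label{thm:main}
Let $X$ be equilateral. There are numbers $\varepsilon_k\to0$ such that, for all large $k$ and every filling $M$ of $X$,
\[
|v_k(M)-w_k-\VR(M)|\le\varepsilon_k .
\]
\end{maintheorem}

The number $v_k(M)$ is a simplicial volume, so it can be estimated by cutting and pasting. We give two applications.

The first concerns symmetry. Let $(G,S)$ be a nontrivial finite Coxeter system. Let $Q$ be a compact oriented surface whose boundary is divided into sides, which may be arcs or circles. Label the sides by elements of $S$, so that two sides meeting at a corner have different labels. Glue copies $gQ$, $g\in G$, by identifying $gQ$ with $gsQ$ along the sides labeled $s$. The result is a closed surface with an action of $G$, which we call a \emph{mirror action} with \emph{chamber} $Q$. On a Riemann surface we require $G$ to act by conformal and anticonformal maps.

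If $G$ is dihedral of order $2n$, the two labels divide $\partial Q$ into a region and its complement. The glued surface is the $n$-th \emph{replica surface}, whose partition function gives the $n$-th R\'enyi entropy of that region in the state prepared by $Q$. The derivation of holographic entropy by Lewkowycz and Maldacena \cite{LM} rests on the hypothesis that the dominant filling keeps the cyclic symmetry of this surface. We prove it for hyperbolic fillings.

\begin{maintheorem}\label{thm:main1}
Let $X$ be a closed Riemann surface of genus at least two with a mirror action of $G$. Then $\cV(X)$ is the infimum of $\VR$ over the fillings to which the action extends by isometries. If the chamber is planar, it is the infimum over those of these fillings that are handlebodies.
\end{maintheorem}

The second application is to the vacuum state, where $Q$ is the upper half-plane. For real numbers $x_1<\dots<x_{2m}$, the replica surface of the $m$ intervals $[x_{2i-1},x_{2i}]$ is
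\begin{equation}\label{eq:curve}
y^n=\prod_{i=1}^m\frac{z-x_{2i-1}}{z-x_{2i}},
\end{equation}
of genus $(n-1)(m-1)$. Each non-crossing pairing $P$ of the $2m$ points gives a symmetric handlebody $H_P$, recalled in Subsection \ref{subsec:intervals}. Faulkner \cite{Faulkner} and Hartman \cite{Hartman} computed the R\'enyi entropies by minimizing over this finite list, on the assumption that no other filling does better. For two intervals, Headrick \cite{Headrick} had predicted a phase transition at cross-ratio $1/2$ for every $n$.

\begin{maintheorem}\label{thm:main2}
Let $X$ be the surface \eqref{eq:curve}, with $(n-1)(m-1)\geq2$. Then
\[
\cV(X)=\min_P\VR(H_P).
\]
If $m=2$ and the four points are normalized to $0,x,1,\infty$, then $\cV$ is a smooth function of $x\in(0,1)$ except for a corner at $x=1/2$, where the least handlebody changes.
\end{maintheorem}

Earlier evidence for these statements came from comparing particular fillings. Yin \cite{Yin} studied non-handlebody fillings and suggested that they never dominate, and Maxfield, Ross and Way \cite{MRW} compared several phases numerically in genus two. Colafranceschi, Marolf and Wang \cite{CMW} gave a cut-and-reflect argument for gravitational actions, conditional on a positive action conjecture. For fillings with incompressible boundary, Bridgeman, Brock and Bromberg \cite{BBB} proved that $\VR\ge0$. We know of no earlier proof of Theorem \ref{thm:main1} or \ref{thm:main2}. Our theorems compare smooth real hyperbolic fillings only, and they do not exclude that a non-symmetric filling ties with a symmetric one.

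Several of our tools are borrowed. Reflection orbifolds built from circle packings go back to Thurston \cite{Thurston} and Brooks \cite{Brooks}, and Kent \cite{Kent} used them to produce deep collars. Interpolation between ends appears in \cite{KM}. Our convergence argument for packings follows \cite{RS,BS}. The basic reflection inequality is that of \cite{AST}; see also \cite{CFW}. We iterate it as in chessboard estimates \cite{FILS,CL}, and we select a shortest curve in the spirit of \cite{MY}.

\subsection*{Outline} Section \ref{sec:polyhedra} contains the construction. In Subsection \ref{subsec:ends} we exchange one Epstein end for another, in Subsection \ref{subsec:packings} we control fine packings, and in Subsection \ref{subsec:volumes} we prove Theorem \ref{thm:main}. Section \ref{sec:applications} contains the applications. Subsection \ref{subsec:doubling} sets up the cutting and doubling, Subsection \ref{subsec:symmetry} proves Theorem \ref{thm:main1}, and Subsection \ref{subsec:intervals} proves Theorem \ref{thm:main2}.

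\section{Polyhedra over circle packings}\label{sec:polyhedra}

A \emph{topological filling} of $X$ is a compact connected oriented $3$-manifold $M$ with $\partial M=X$. It is \emph{hyperbolizable} if its interior admits a convex cocompact hyperbolic metric. By Thurston's theorem, this holds exactly when $M$ is irreducible and $\pi_1M$ contains no $\ZZ^2$. In that case each point $X'$ of the Teichm\"uller space of $X$ is the conformal boundary of a unique such metric, and we write $\VR(M,X')$ for its renormalized volume. We refer to \cite{Kapovich} for these facts.

Throughout this section $X'$ lies in the Teichm\"uller ball of radius $1$ about $X$. Implied constants may depend on $X$, but never on $M$ or $X'$.

\subsection{Exchanging Epstein ends}\label{subsec:ends}

Let $h$ be the Poincar\'e metric of $X'$. In Epstein's coordinates the end of $M$ has the metric
\begin{equation}\label{eq:end}
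dr^2+h(A_r\cdot,A_r\cdot),\qquad A_r=\cosh r\,\mathrm{Id}+e^{-r}q .
\end{equation}
Here $q$ is a traceless self-adjoint Codazzi tensor. It is a constant multiple of the real part of the Schwarzian derivative of the projective structure on $X'$, relative to the Fuchsian one \cite{KS}. The case $q=0$, $r\geq0$, is one half of a Fuchsian manifold.

Nehari's inequality, applied to embedded discs of $X'$, gives $|q|=O(1)$. The differential of $\VR(M,\cdot)$ is a constant multiple of the pairing with this Schwarzian derivative \cite{KS}. Hence
\begin{equation}\label{eq:Lipschitz}
|\VR(M,X')-\VR(M,X)|=O\big(d_{\rm Teich}(X,X')\big).
\end{equation}

Let $\Omega$ be the domain of discontinuity, with Poincar\'e density $\rho$, and let $\nu_p$ be the density of the visual metric seen from $p\in\HH^3$. The leaf at level $r$ is the envelope of the horospheres $\{p:\nu_p(z)=e^r\rho(z)\}$, $z\in\Omega$.

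\begin{lemma}\label{lem:end}
There is $R_0=O(1)$ such that, for $r\ge R_0$, the leaves are embedded and bound compact convex sets $N_r$. If a round disc $D\subset\Omega$ has Poincar\'e diameter at most $\delta$, and $\coth(\delta/2)>e^r\geq e^{R_0}$, then the half-space over $D$ misses the lift of $N_r$.
\end{lemma}

\begin{proof}
The first claim is known (see \cite[Section 3]{BBB}); we recall why $R_0$ is uniform. Choose $R_0$ so that $A_r$ and $\partial_rA_r$ are positive definite for $r\geq R_0$. The leaves are then immersed and strictly convex. Decrease $r$ from infinity, and suppose that a first non-embedded leaf appears. Its lift lies in a convex set that is supported by its tangent planes. At a double point the two tangent planes therefore agree, and the two normals are opposite, because they point to different points of $\Omega$. The convex set then lies in a plane, which contradicts strict convexity.

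For the second claim, let $p$ lie in the half-space. Let $z\in D$ be the endpoint of the ray through $p$ perpendicular to the boundary plane, and let $\rho_D$ be the Poincar\'e density of $D$. By the Schwarz lemma,
\[
\nu_p(z)\ge\rho_D(z)\ge\coth(\delta/2)\rho(z)>e^r\rho(z).
\]
So $p$ lies in an open horoball that is tangent to the lift of $N_r$ from outside.
\end{proof}

For a Riemannian $3$-manifold we put
\[
I=\int\big(\Scal_-/6\big)^{3/2}\,d\!\vol,\qquad \Scal_-=\max(-\Scal,0).
\]
For a hyperbolic metric this is the volume. Let $c(R)=2\pi|\chi(X)|\int_0^R\cosh^2r\,dr$ be the volume of the Fuchsian collar $X'\times[0,R]$.

\begin{lemma}\label{lem:exchange}
For $R\geq R_0+1$ large, the following hold.
\begin{enumerate}
\item $\vol(N_R)=c(R)+\VR(M,X')+O(e^{-2R})$.
\item $N_R$ carries a metric that is Fuchsian near its boundary $\{r=R\}$, has sectional curvatures $-1+O(e^{-2R})$, and has $I=c(R)+\VR(M,X')+O(e^{-2R})$.
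\item $X'\times[0,R]$ carries a metric that is Fuchsian near $r=0$, equals \eqref{eq:end} near $r=R$, and has $I=c(R)+O(e^{-2R})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pm\lambda$ be the eigenvalues of $q$. The leaf at level $r$ has area $\int(\cosh^2r-e^{-2r}\lambda^2)\,da_h$, and $\int H\,da$ is half the derivative of this area. Substituting in \eqref{eq:VR} gives (1).

For (2) and (3), replace $e^{-r}$ in \eqref{eq:end} by a function $u(r)$ that passes between $e^{-r}$ and $0$, in the required order, on $[R-1,R]$. We can take $u,u',u''=O(e^{-R})$ there. Put $a_\pm=\cosh r\pm u\lambda$.

Both $A_r$ and $\partial_rA_r$ are still Codazzi tensors for $h$. So the leaves have intrinsic curvature $-1/(a_+a_-)$, their shape operators $A_r^{-1}\partial_rA_r$ satisfy the Codazzi equation, and the curvature operator is diagonal. Its sectional curvatures are
\[
-\frac{a_\pm''}{a_\pm}=-1\mp\frac{(u''-u)\lambda}{a_\pm},
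\qquad
-\frac{1+a_+'a_-'}{a_+a_-}=-\frac{\cosh^2r-u'^2\lambda^2}{\cosh^2r-u^2\lambda^2}.
\]
Each is $-1+O(e^{-2R})$. The first-order errors cancel in the sum, so $\Scal=-6+O(e^{-4R})$. The volume density is $a_+a_-=\cosh^2r+O(e^{-2R})$. Thus the slab $R-1\le r\le R$ contributes $c(R)-c(R-1)+O(e^{-2R})$ to $I$. Together with (1), this proves (2) and (3).
\end{proof}

\subsection{Fine circle packings}\label{subsec:packings}

From now on in this section $X$ is equilateral. The regions between the discs of a circle packing with nerve $\tau_k$ are curvilinear triangles, called \emph{interstices}. The \emph{dual disc} of an interstice is bounded by the circle through its three vertices. It is covered by the interstice and the three adjacent discs.

We use two lemmas of Rodin and Sullivan \cite{RS} on packings in the plane. By the ring lemma, the ratio of the radii of two tangent interior circles is bounded in terms of their degrees. By the hexagonal packing lemma, this ratio tends to $1$ as the number of surrounding generations with hexagonal combinatorics tends to infinity.

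\begin{lemma}\label{lem:packing}
There are numbers $\delta_k\to0$ with the following property. Let $X''$ be a component of the conformal boundary of a convex cocompact manifold, and suppose that it carries a circle packing with nerve $\tau_k$, which marks it. Then $d_{\rm Teich}(X,X'')\le\delta_k$, and all discs and dual discs have Poincar\'e diameter at most $\delta_k$.
\end{lemma}

\begin{proof}
In the flat cone metric of $X$, place at each vertex of $\tau_k$ a disc whose radius is half an edge. Define $f:X\to X''$ on each interstice as the M\"obius map onto the corresponding interstice that respects the vertices.

To extend $f$ over a disc, lift its target to $\Omega$ and use a Euclidean chart in which $\infty$ is a limit point. The lifted packing is then a packing in the plane. Extend $f$ radially, using the conformal coordinate of the cone if the center is a cone point.

The degrees of $\tau_k$ are bounded independently of $k$. By the ring lemma, the map on the boundary circle is uniformly bi-Lipschitz after rescaling. So $f$ is $K$-quasiconformal, with $K$ independent of $k$ and $X''$. By the hexagonal packing lemma, the dilatation on a disc tends to $1$ as the combinatorial distance from its center to the vertices of $\tau_1$ tends to infinity.

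Hence, along any sequence of such surfaces with $k\to\infty$, the Beltrami coefficients of the maps $f$ stay in a fixed disc of radius less than $1$ and tend to $0$ in measure. Their normalized lifts converge to the identity, so $X''\to X$ in Teichm\"uller space. Finally, $K$-quasiconformal maps of hyperbolic surfaces are uniformly equicontinuous. So the diameters of the discs and interstices tend to $0$, and with them those of the dual discs.
\end{proof}

\subsection{Renormalized volume from right-angled polyhedra}\label{subsec:volumes}

We write $\|\cdot\|$ for simplicial volume, taken relative to the torus boundary components or cusps, and $\vt$ for the volume of the regular ideal tetrahedron. We use the following standard properties \cite{Gromov,Thurston}. The quantity $\vt\|\cdot\|$ is the volume for hyperbolic manifolds of finite volume. Simplicial volume is additive under connected sum and under gluing along incompressible tori. It is multiplicative under finite covers, it does not increase under Dehn filling, and a proper map of degree $d$ divides it by at least $|d|$.

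\begin{defi}
Join the midpoints of the edges in each triangle of $\tau_k$, and then delete the midpoints. This divides $X$ into ideal polygons: a \emph{vertex face} around each vertex and a \emph{triangle face} inside each triangle. Given a topological filling $M$, double it along the vertex faces, and double the result along the triangle faces. We obtain a manifold $\widehat M$ with one torus end for each edge of $\tau_k$, and we put
\[
v_k(M)=\tfrac14\vt\|\widehat M\|.
\]
We use the same notation when $M$ has other boundary components. Those that are copies of $X$ carrying $\tau_k$ are doubled in the same way, and the others are left as boundary.
\end{defi}

The group $(\ZZ/2)^2$ acts on $\widehat M$ by reflections, and folding gives a retraction of $\widehat M$ onto each of its four copies of $M$.

We need Perelman's volume inequality: a closed orientable $3$-manifold $Z$ with $\Scal\ge-6$ has volume at least $\vt\|Z\|$ (see \cite{AST,KL}). It implies that every metric on $Z$ satisfies
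\begin{equation}\label{eq:Perelman}
\vt\|Z\|\le I .
\end{equation}
Indeed, if $\|Z\|>0$, scaling shows that $Z$ has no metric with $\Scal\geq0$. So the given metric has a conformal multiple, with factor $\phi^4$, of scalar curvature $-6$. The Yamabe equation gives $6\int\phi^6\le\int\Scal_-\phi^2$, and then $\int\phi^6\le I$ by H\"older's inequality.

Inequality \eqref{eq:Perelman} also holds for complete metrics whose ends are hyperbolic cusps with incompressible tori. To see this, truncate the cusps far out and make the warping function constant near the new boundary, keeping the curvature bounded. This changes $I$ by an arbitrarily small amount. Then apply \eqref{eq:Perelman} to the double.

By the Koebe--Andreev--Thurston theorem \cite[Chapter 13]{Thurston}, there is a hyperbolic surface $X_k$ that carries a circle packing with nerve $\tau_k$. Let $F_k$ be one half of the Fuchsian manifold of $X_k$, with the half-spaces over the discs and dual discs removed, and let $w_k=\vol(F_k)$. Eight copies of $F_k$ form a complete hyperbolic metric on $\widehat{X\times[-1,1]}$, so
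\begin{equation}\label{eq:reference}
\vt\big\|\widehat{X\times[-1,1]}\big\|=8w_k .
\end{equation}

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:approx}
There are $k_0$ and $\varepsilon_k\to0$ such that, for $k\ge k_0$ and every hyperbolizable topological filling $M$, the manifold $\widehat M$ is hyperbolic of finite volume and
\[
|v_k(M)-w_k-\VR(M,X)|\le\varepsilon_k .
\]
\end{theorem}

\begin{proof}
Fix a large $R$. By Lemmas \ref{lem:end} and \ref{lem:packing}, once $k$ is large in terms of $R$ and $X$, all the half-spaces removed below lie beyond level $R+1$ of the relevant end.

Give $M$ the conformal boundary $X_k$. In $F_k$, replace the collar $\{r\le R\}$ by $N_R$, with the metric of Lemma \ref{lem:exchange}(2). The faces are unchanged, so four copies of the result form a smooth complete metric of finite volume on $\widehat M$. Its curvature is pinched and negative, and its ends are hyperbolic cusps. Therefore $\widehat M$ is irreducible, atoroidal and not Seifert fibered, so it is hyperbolic by Thurston's theorem. By \eqref{eq:Perelman},
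\begin{equation}\label{eq:upper}
v_k(M)\le w_k+\VR(M,X_k)+O(e^{-2R}).
\end{equation}

For the opposite inequality we use Thurston's theorem in its form for Haken reflection orbifolds \cite{Kapovich}. It allows us to take the reflections of $\widehat M$ to be isometries. Each copy of $M$ is then a convex manifold of volume $v_k(M)$, whose faces are totally geodesic and meet at right angles. Its universal cover is a convex polyhedron in $\HH^3$.

Let $\Gamma\cong\pi_1M$ be the deck group. The vertex faces of the polyhedron rest on the circles of a $\Gamma$-invariant packing, and the triangle faces rest on the dual circles. As in \cite{Brooks}, the discs and interstices fill the domain of discontinuity of $\Gamma$. Thus $\HH^3/\Gamma$ is a convex cocompact structure on $M$ whose conformal boundary $X'$ carries a packing with nerve $\tau_k$. Our polyhedral manifold is obtained from it by removing the half-spaces over the discs and dual discs.

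In this polyhedral manifold, replace $N_R$ by the collar of Lemma \ref{lem:exchange}(3). Double along $\{r=0\}$ and then along the faces. This gives a metric on $\widehat{X\times[-1,1]}$ made of eight copies of the modified piece. By \eqref{eq:Perelman}, \eqref{eq:reference} and Lemma \ref{lem:exchange}(1),
\begin{equation}\label{eq:lower}
w_k\le v_k(M)-\VR(M,X')+O(e^{-2R}).
\end{equation}

By Lemma \ref{lem:packing} and \eqref{eq:Lipschitz}, we may replace $X_k$ and $X'$ by $X$ in \eqref{eq:upper} and \eqref{eq:lower} at a cost of $O(\delta_k)$. No constant depends on $M$, and $R$ can be taken arbitrarily large.
\end{proof}

\section{Applications}\label{sec:applications}

We recall the basic properties of a mirror action on a closed surface $Y$, which need not be connected; see \cite[Chapter 5]{Davis}. A \emph{reflection} is a conjugate in $G$ of an element of $S$, and its fixed set is its \emph{wall}.
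\begin{itemize}
\item The chamber $Q$ meets every orbit exactly once. The stabilizer of a point is generated by the reflections that fix it, and it permutes transitively the chambers that contain the point.
\item The wall of a reflection $\sigma$ divides $Y$ into two halves $Y^\pm$, which $\sigma$ exchanges. For $s\in S$, the half containing $Q$ is the union of the chambers $gQ$ for which $sg$ is longer than $g$.
\end{itemize}

\subsection{Cutting and doubling}\label{subsec:doubling}

We first reduce to equilateral surfaces.

\begin{lemma}\label{lem:dense}
A Riemann surface $X$ with a mirror action is a limit in Teichm\"uller space of $G$-invariant equilateral structures whose triangulations are $G$-invariant and contain the walls in their $1$-skeleta.
\end{lemma}

\begin{proof}
The quotient of $X$ by the orientation-preserving subgroup is the double of $Q$. It carries a nonconstant meromorphic function that intertwines its reflection with complex conjugation. Pull this function back to a function $\varphi$ on $X$, which is real on the walls.

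View the sphere as a regular octahedron, with the real line as an equator made of edges. Under repeated subdivision, the vertices become dense in the sphere and in the equator. So there is a diffeomorphism $\psi$, arbitrarily close to the identity and commuting with conjugation, that moves the critical values of $\varphi$ to vertices of some subdivision. Pull back that triangulation and the conformal structure by $\psi\circ\varphi$.
\end{proof}

Until the proof of Theorem \ref{thm:symmetry}, we assume that $X$ is such an equilateral surface. We fix $k\geq k_0$ and write $v=v_k$.

\begin{lemma}\label{lem:reduce}
For every topological filling $M$ there is a hyperbolizable topological filling $M^\flat$ with $v(M^\flat)\le v(M)$, such that every loop in $X$ that is null-homotopic in $M$ is null-homotopic in $M^\flat$.
\end{lemma}

\begin{proof}
Passing to the prime summand that contains $X$ does not increase $v$ and does not change which loops die. So assume that $M$ is irreducible. Cut $M$ along a maximal family of disjoint, non-parallel incompressible tori, and let $M_0$ be the piece containing $X$. Since $\widehat M$ retracts onto $M$, the tori are incompressible in $\widehat M$. Hence $\|\widehat{M_0}\|\le\|\widehat M\|$.

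The group $\pi_1M_0$ injects into $\pi_1M$. The piece $M_0$ is irreducible, atoroidal and not Seifert fibered, so it has a geometrically finite structure whose only cusps are its tori. All sufficiently long Dehn fillings of these tori are convex cocompact \cite{BO,Bromberg}. Take one of them for $M^\flat$.
\end{proof}

The volumes of hyperbolic $3$-manifolds of finite volume form a well-ordered set \cite[Chapter 6]{Thurston}. By Theorem \ref{thm:approx} and Lemma \ref{lem:reduce}, the function $v$ therefore attains a minimum $v_{\min}$ over all topological fillings. We call $M$ \emph{minimal} if it is hyperbolizable and $v(M)=v_{\min}$.

We will build a symmetric minimal filling from the boundary inward.

\begin{defi}\label{def:body}
A \emph{$G$-compression body} $B$ has outer boundary $X$ and an inner boundary $Y$, and is obtained from $X\times[0,1]$ by finitely many steps of the following kind. Choose a $G$-invariant family of disjoint simple closed curves in the inner boundary, transverse to the walls and missing the corners. Attach $2$-handles along them equivariantly, and cap off all resulting spheres with balls.
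\end{defi}

Such a family meets the chamber in circles and properly embedded arcs, and the new chamber is easy to describe. We cut along each circle and cap off with two discs. We cut along each arc. If its ends lie on sides with the same label, the two new sides receive that label. If the labels differ, each new side is divided by a new corner and receives both labels.

So $G$ acts on $Y$ by a mirror action, whose chamber we denote by $Q_Y$. Each reflection divides $B$ into two halves. Its fixed set meets each handle in at most one band, and each capping ball in at most one disc.

Let $\cM(B)$ be the set of minimal fillings that \emph{contain} $B$, in the sense that the identity of $X$ extends to an embedding of $B$. For $M\in\cM(B)$, let $M'$ be the closure of $M\setminus B$. It is irreducible and has boundary $Y$, and $M$ is obtained from $M'$ and some balls by attaching $1$-handles. By Dehn's lemma, a simple closed curve in $Y$ is null-homotopic in $M$ exactly when it bounds a disc in $M'$. We then call it a \emph{meridian} of $M$.

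Every loop in $B$ is homotopic into $X$. So Lemma \ref{lem:reduce} and Dehn's lemma give the following:
\begin{equation}\label{eq:flat}
\parbox{0.82\textwidth}{If a topological filling $M$ contains $B$ and $v(M)\le v_{\min}$, then $M^\flat\in\cM(B)$, and every simple closed curve in $Y$ that is null-homotopic in $M$ is a meridian of $M^\flat$.}
\end{equation}

The geometric input for the rest of the proof is \cite[Theorem 9.1]{AST}. Let $Z$ be a hyperbolic $3$-manifold of finite volume, and let $\Sigma\subset Z$ be a properly embedded incompressible surface. Let $D(Z|\Sigma)$ be obtained by cutting along $\Sigma$ and doubling along the new boundary. Then
\begin{equation}\label{eq:AST}
\|Z\|\ge\tfrac12\|D(Z|\Sigma)\| .
\end{equation}

\begin{lemma}\label{lem:reflect}
Let $M\in\cM(B)$, and let $\sigma$ be a reflection with halves $Y^\pm$. There is a $\pi_1$-injective surface $\Sigma\subset M'$, bounded by the wall of $\sigma$ in $Y$, that divides $M'$ into parts $M'_\pm$ with $M'_\pm\cap Y=Y^\pm$. Let $DM'_\pm$ be their doubles along $\Sigma$, with boundaries identified with $Y$ by $\sigma$. For each sign, there is a member of $\cM(B)$ in which every simple closed curve of $Y$ that is null-homotopic in $DM'_\pm$ is a meridian.
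\end{lemma}

\begin{proof}
Extend to $M'$ a function that is positive on the interior of $Y^+$ and negative on the interior of $Y^-$, with $0$ as a regular value. Compress its zero set as far as possible and discard the spheres. This gives $\Sigma$.

Let $\Sigma_M=\Sigma\cup\Fix(\sigma|_B)$. It divides $M$ into two parts. Their doubles, after discarding closed components, are topological fillings $M_\pm$ made from $B$ and $DM'_\pm$.

We check that $\Sigma_M$ gives an incompressible surface in $\widehat M$. Suppose that we attach $1$-handles to a $3$-manifold, and extend a $\pi_1$-injective surface by at most one band in each handle. The new surface is again $\pi_1$-injective, by the normal form for graphs of groups with trivial edge groups. Applying this to the steps of Definition \ref{def:body}, in reverse order, shows that $\Sigma_M$ is $\pi_1$-injective in $M$.

The boundary of $\Sigma_M$ lies in the $1$-skeleton of $\tau_k$. It misses the triangle faces, and it crosses each vertex face in at most one arc. Doubling along the vertex faces amounts to attaching $1$-handles between two copies of $M$, so the doubled surface is again $\pi_1$-injective. The second doubling retracts onto the first. We conclude that the preimage $\widehat\Sigma$ of $\Sigma_M$ in $\widehat M$ is $\pi_1$-injective.

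Its components have negative Euler characteristic, since $M$ is atoroidal and each boundary curve of $\Sigma_M$ has at least three edges. As $\tau_k$ is invariant under $\sigma$, the manifold $D(\widehat M|\widehat\Sigma)$ contains $\widehat{M_+}$ and $\widehat{M_-}$ as components. By \eqref{eq:AST},
\[
v_{\min}=v(M)\ge\tfrac12\big(v(M_+)+v(M_-)\big).
\]
Neither term on the right is less than $v_{\min}$, so both are equal to it. Now apply \eqref{eq:flat}.
\end{proof}

\subsection{Symmetric fillings of least volume}\label{subsec:symmetry}

The next lemma turns an arbitrary compression into a symmetric one.

\begin{lemma}\label{lem:compress}
Suppose that some member of $\cM(B)$ has a meridian that is essential in $Y$. Then $B$ can be enlarged by one step of Definition \ref{def:body}, along a nonempty family of essential curves, to a $G$-compression body $B_1$ with $\cM(B_1)\ne\emptyset$.
\end{lemma}

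\begin{proof}
Give $Y$ a $G$-invariant metric of curvature $-1$ or $0$ on each component, so that the walls are geodesic. Among all essential meridians of all members of $\cM(B)$, let $\gamma$ be a shortest one. It exists because the length spectrum is discrete, and it is a simple closed geodesic. The group $G$ acts on $\cM(B)$ by changing the identification of the boundary, so we may assume that $\gamma$ meets $Q_Y$.

\smallskip
\emph{Step 1: if the wall of a reflection $\sigma$ meets $\gamma$, then $\sigma\gamma=\gamma$.}
This is clear if $\gamma$ lies in the wall, so assume that they are transverse. Let $\gamma$ bound a disc $\Delta\subset M'$, and take $\Sigma$ from Lemma \ref{lem:reflect}. Since $\Sigma$ is incompressible, we can arrange that $\Delta\cap\Sigma$ consists of arcs. These arcs cut off at least two outermost half-discs. One of them meets $\gamma$ in an arc $\alpha$ of at most half the length of $\gamma$.

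The double of this half-disc shows that $\alpha\cup\sigma\alpha$ bounds a disc in $DM'_+$ or in $DM'_-$. So it is a meridian of a member of $\cM(B)$. It is essential: otherwise it would bound an invariant disc in $Y$, and $\alpha$ would form a geodesic bigon with the wall. It is no longer than $\gamma$, so by minimality it is a geodesic. Since it shares the arc $\alpha$ with $\gamma$, it equals $\gamma$.

\smallskip
\emph{Step 2: the translates of $\gamma$ are equal or disjoint.}
Let $G_\gamma$ be generated by the reflections whose walls meet $\gamma$. It preserves $\gamma$, and it contains the stabilizer of every point of $\gamma$. The intersection of $\gamma$ with $G_\gamma Q_Y$ is therefore open and closed in $\gamma$, so $\gamma\subset G_\gamma Q_Y$.

Suppose that $g\gamma$ meets $\gamma$. Then $gg_1p=g_2p'$ for some $g_1,g_2\in G_\gamma$ and $p,p'\in\gamma\cap Q_Y$. This forces $p=p'$. Hence $g_2^{-1}gg_1$ fixes $p$, and $g\in G_\gamma$.

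\smallskip
\emph{Step 3: all translates of $\gamma$ are meridians of a single member of $\cM(B)$.}
Let $s_\ell\cdots s_1$ be a reduced word for the longest element of $G$. Let $G_j$ be the set of products of subwords of $s_j\cdots s_1$. Then $G_0=\{1\}$, $G_j=G_{j-1}\cup s_jG_{j-1}$ and $G_\ell=G$, and each $G_j$ is closed downward in the Bruhat order.

Suppose that the curves $g\gamma$, $g\in G_{j-1}$, are meridians of $M\in\cM(B)$. Apply Lemma \ref{lem:reflect} to $s=s_j$, with $Y^+$ the half containing $Q_Y$. Every element of $G_j$ is $g$ or $sg$ for some $g\in G_{j-1}$ with $sg$ longer than $g$. For such $g$, the curve $g\gamma$ meets $Y^+$. By Step 1 there are three cases.
\begin{itemize}
\item The curve misses the wall. Its disc can be made disjoint from $\Sigma$, and then lies in $M'_+$.
\item The curve is invariant under $s$ and crosses the wall in two points. Its disc can be made to meet $\Sigma$ in one arc, and we double the half that lies in $M'_+$.
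\item The curve is a component of the wall. It is null-homotopic in $\Sigma$, because $\Sigma$ is $\pi_1$-injective.
\end{itemize}
In each case both $g\gamma$ and $sg\gamma$ are null-homotopic in $DM'_+$. So the curves indexed by $G_j$ are meridians of one member of $\cM(B)$, and the claim follows by induction.

\smallskip
Finally, take the boundary of a thin metric neighborhood of $G\gamma$. It is an invariant family of essential meridians, transverse to the walls and missing the corners. These curves bound disjoint discs in $M'$, and the spheres that result bound balls. So $M$ contains the enlarged body $B_1$.
\end{proof}

It remains to deal with an incompressible inner boundary. We do so by folding it onto itself.

\begin{lemma}\label{lem:fold}
Let $M\in\cM(B)$, and suppose that $Y$ is nonempty and incompressible in $M$.
\begin{enumerate}
\item If $\partial Q_Y\neq\emptyset$, then some member of $\cM(B)$ has a meridian that is essential in $Y$.
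\item If $\partial Q_Y=\emptyset$, then the action of $G$ extends to some minimal filling.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $M$ is atoroidal, the components of $Y$ have genus at least two. The four copies of $Y$ are incompressible in $\widehat M$. Let $D\widehat B$ be the double of $\widehat B$ along these copies. By \eqref{eq:AST},
\begin{equation}\label{eq:inner}
\|\widehat M\|\ge\tfrac12\|D\widehat B\| .
\end{equation}

(1) Let $s$ be the label of a side of $Q_Y$. Form $M^*$ from $B$ by identifying each $y\in Y$ with $sy$. This is a topological filling, homeomorphic to the union of $B$ and $Y^+\times[0,1]$, so it contains $B$.

Let $B_2$ consist of two copies of $B$ glued along $Y$ by $s$. The identity on each copy defines a map $B_2\to M^*$ of degree two, and hence a proper map $\widehat{B_2}\to\widehat{M^*}$ of degree two. Since $s$ extends over $B$ and preserves $\tau_k$, we have $\widehat{B_2}\cong D\widehat B$. So \eqref{eq:inner} gives $v(M^*)\le v(M)$.

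A component of $Y$ that meets the wall of $s$ is the double of a surface with negative Euler characteristic. The double of an essential arc in that surface is essential in $Y$ and null-homotopic in $M^*$. Now apply \eqref{eq:flat}.

(2) Here $Y=G\times Q_Y$. Choose $s\in S$, and form $M^*$ from $B$ by identifying $(g,p)$ with $(gs,p)$. This identification reverses the orientation of $Y$ and commutes with $G$. So $M^*$ is a topological filling to which the action extends.

Consider the orbifold obtained from $\widehat B/G$ by making the image of the inner boundary a mirror. It is covered by $\widehat{M^*}$ with degree $|G|$, and by $D\widehat B$ with degree $2|G|$. Passing to a common finite cover gives $\|\widehat{M^*}\|=\frac12\|D\widehat B\|$. Hence $v(M^*)\le v(M)$.

The manifold $M^*$ is irreducible, since $B$ is irreducible and $Y$ is incompressible in $B$. The groups of the components of $Y$ are distinct factors in a free product decomposition of $\pi_1B$, so they form a malnormal family. Also $\pi_1B$ contains no $\ZZ^2$. It follows that $\pi_1M^*$ contains no $\ZZ^2$. Thus $M^*$ is hyperbolizable, and therefore minimal.
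\end{proof}

\begin{theorem}[Theorem \ref{thm:main1}]\label{thm:symmetry}
Let $X$ be a closed Riemann surface of genus at least two with a mirror action of $G$. Then $\cV(X)$ is the infimum of $\VR$ over the fillings to which the action extends by isometries. If the chamber is planar, it is the infimum over the $G$-compression bodies with empty inner boundary, which are handlebodies.
\end{theorem}

\begin{proof}
First let $X$ be equilateral as in Lemma \ref{lem:dense}, and fix $k\ge k_0$. Consider the $G$-compression bodies $B$ with $\cM(B)\neq\emptyset$; the product $X\times[0,1]$ is one of them. Choose $B$ so that the sum of $2\,\mathrm{genus}-1$ over the components of $Y$ is least. Compressing along a nonempty family of essential curves lowers this sum. So by Lemma \ref{lem:compress} and the loop theorem, $Y$ is incompressible in every member of $\cM(B)$. By Lemma \ref{lem:fold}(1), $Q_Y$ has no boundary.

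If $Y$ is empty, then $B$ itself is a minimal filling and a handlebody. Otherwise Lemma \ref{lem:fold}(2) applies. In both cases we obtain a minimal filling $M_k$ to which the action extends. If $Q$ is planar, then so is every component of $Q_Y$. A closed planar component would give spheres in $Y$, and these have been capped off. So $Y$ is empty in this case.

Now let $M$ be any filling of $X$. Since $v_k(M_k)\le v_k(M)$, Theorem \ref{thm:approx} gives
\[
\VR(M_k,X)\le\VR(M,X)+2\varepsilon_k .
\]
Letting $k\to\infty$ shows that $\cV(X)$ is the infimum over the hyperbolizable topological fillings to which the action extends, and over the stated handlebodies when $Q$ is planar.

These classes of topological fillings do not depend on the conformal structure. By \eqref{eq:Lipschitz}, the infimum of $\VR$ over any fixed class is continuous on Teichm\"uller space. So Lemma \ref{lem:dense} extends the conclusion to all $X$.

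Finally, each element of $G$ extends to a homeomorphism of such a filling, and preserves its conformal boundary up to orientation. By uniqueness of the convex cocompact structure, it extends to an isometry.
\end{proof}

\subsection{R\'enyi entropies of intervals}\label{subsec:intervals}

Let $G=\langle s,t\rangle$ be dihedral of order $2n$. Let $Q$ be the closed upper half-plane, including $\infty$, with corners $x_1,\dots,x_{2m}$ and sides labeled alternately $s$ and $t$. The glued surface is \eqref{eq:curve}.

View $Q$ as the upper hemisphere of the boundary of a $3$-ball. A non-crossing pairing $P$ is a family of $m$ disjoint chords in the lower hemisphere that join the corners in pairs. Give each region between the chords the common label of the sides that it touches. Gluing $2n$ copies of the ball according to these labels gives $H_P$. It is an $n$-fold cyclic cover of a ball, branched over $m$ trivial arcs, and so it is a handlebody. These are the fillings used in \cite{Faulkner,Hartman}.

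\begin{theorem}[Theorem \ref{thm:main2}]
For the surface \eqref{eq:curve} with $(n-1)(m-1)\ge2$, we have $\cV(X)=\min_P\VR(H_P)$. For $m=2$, with corners $0,x,1,\infty$, the difference between the renormalized volumes of the two handlebodies has nowhere vanishing derivative in $x$, and it is zero at $x=1/2$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:symmetry}, it suffices to show that the handlebodies $B$ constructed in its proof are of the form $H_P$. Circles in a disc are inessential, so at every stage the chamber is cut only along arcs, and all the pieces are discs. A piece is capped off when it gives spheres, that is, when it has zero or two corners.

The chamber of $B$ is therefore made of balls, one for each final piece, glued along one disc for each cut. The gluing follows the pattern of a tree. So the chamber is a ball, whose boundary consists of $Q$ and a second disc divided into regions labeled $s$ and $t$.

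Consider the curves that separate regions with different labels. Each of the final balls contains at most one arc of them, and each cutting disc contains at most one of their points. Because the pattern is a tree, none of these curves is closed. They are thus disjoint chords that pair the corners, and $B=H_P$ for this pairing. There are finitely many pairings, so the infimum is attained.

Now let $m=2$, and let $H_1,H_2$ be the two handlebodies. As $x$ varies, $X$ traces out the $G$-invariant locus in Teichm\"uller space. This is a smooth curve, whose cotangent line is the space of $G$-invariant holomorphic quadratic differentials. The Schwarzian derivatives of $H_1$ and $H_2$ belong to this line.

They are never equal. Indeed, the double of an arc of $Q$ joining the two sides labeled $s$ bounds a disc in one handlebody, and the corresponding curve for $t$ bounds a disc in the other. These two curves cross exactly once, so they cannot both bound discs in the same manifold. The two projective structures therefore have different holonomy.

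By the variation formula used in \eqref{eq:Lipschitz}, the derivative of $\VR(H_1)-\VR(H_2)$ in $x$ never vanishes. At $x=1/2$, the map $z\mapsto1-\bar z$ preserves $Q$ and exchanges the two labels. It exchanges $H_1$ and $H_2$, so their renormalized volumes agree there. The minimum of these two smooth functions thus has exactly one corner, at $x=1/2$.
\end{proof}

\end{document}
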